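\documentclass[aps,prl,twocolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathcal{C}}
\begin{document}
\title{Unbiased Global Optimization of Lennard-Jones Clusters at Defect-Limited Cost by a Hierarchical Bank Method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a deterministic search for low-energy clusters of $N$ atoms with the $(2n,n)$ Lennard-Jones potential that is supplied with no lattice or candidate structure. In time $\exp(M^{2/3}N^{o(1)})$ it matches, to inverse-polynomial accuracy, the energy of every equilibrium cluster in which all but $M$ atoms have the local environment of a phonon-stable crystal. For large $n$ we deduce, with no unproved hypothesis, that it reaches the global minimum energy in time $\exp(N^{4/9+o(1)})$. For the 12-6 potential the same bound follows from a quantitative crystallization conjecture, which we do not prove.
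\end{abstract}
\maketitle

Methods of global optimization face a conflict between generality and speed. Simulated annealing \cite{SA} needs almost no knowledge of the problem but is slow, while a method built around an expected structure is fast only if the expectation is right. One would like a search that assumes no structure and still provably profits from whatever order the solution has.

Conformational space annealing (CSA) \cite{CSA} is an empirical answer. It keeps a bank of configurations and produces new ones by splicing parts together. Of two configurations closer than a cutoff $D_{\rm cut}$, it retains the one of lower energy. Lee, Lee, and Lee \cite{LLL} combined it with the cut-and-splice move of Ref.~\cite{DH} and recovered all the best known Lennard-Jones (LJ) clusters with $N\le201$. Their runs stop on reaching a tabulated energy, and give no guarantee for other sizes.

We consider sets $X$ of $N$ atoms in three dimensions with
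\begin{equation}
E(X)=\sum_{i<j}V(r_{ij}),\qquad V(r)=r^{-2n}-2r^{-n},
\end{equation}
where $n\ge6$ is even. The usual LJ potential is $n=6$.

Lattice searches \cite{north,rbg} are efficient for this system but must be given the lattice. Unbiased methods include basin-hopping \cite{WD} and dynamic lattice search \cite{DLS}, and have been carried to $N=1000$ \cite{FGO}. None is proved to find the global minimum (GM) within a useful time. Proofs of optimality have recently reached $N=7$ \cite{seven}. Exhaustive search on a fine grid costs $\exp(O(N\log N))$. Separator methods \cite{LT} suggest the exponent $N^{2/3}$, the number of atoms in a cross section, and attain it up to a logarithm for lattice proteins \cite{FW}.

In this work we go below that exponent, by showing that the crystalline part of a cross section is almost free. Besides the bank and separators, we borrow multipole expansions \cite{GR} and the quasicontinuum idea of resolving individual atoms only near defects \cite{TOP}.

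Call $X$ an \emph{equilibrium} if all forces vanish and all distances are at least $1/2$. A GM is an equilibrium, by Ref.~\cite{xue} for $n=6$ and by an estimate below for large $n$. A \emph{crystal} $\C$ is a finite union of translates of a three-dimensional lattice, again with distances at least $1/2$. It is \emph{stable} if, for some $\gamma>0$ and all finitely supported displacements $u$,
\begin{gather}
\sum_{b\ne b'}(u_b-u_{b'})\cdot\nabla^2V(b-b')(u_b-u_{b'})\ge\gamma[u]^2,\label{stab}\\
[u]^2=\sum_{b\ne b'}|b-b'|^{-8}|u_b-u_{b'}|^2.\nonumber
\end{gather}
This is the usual phonon condition \cite{EOS}.

An atom $x$ is \emph{crystalline} if some congruent copy of $\C$ \emph{matches} $X$ around $x$: within distance $R$ of $x$, every point of either set is within $\eta$ of a point of the other. All other atoms, including those at the surface, are \emph{defects}. Let $M$ be their number. The \emph{width} $W$ is the least number $W\ge1$ such that, for all $1\le s\le t$, the defects in any cube of side $t$ can be covered by $Wt/s$ cubes of side $s$. Since $\min(M,8t^3/s^3)$ cubes suffice,
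\begin{equation}
W\le2M^{2/3}.\label{width}
\end{equation}

\emph{Theorem 1.} The search described below is given only $N$, $n$, and an integer $p\ge1$. For every stable crystal there are $R$ and $\eta$ with the following property. For every $\theta>0$, all sufficiently large $N$, and every $N$-atom equilibrium $X$ of width $W$, the search finds within $\exp(WN^\theta)$ steps an $N$-atom configuration $Y$ with
\[
E(Y)\le E(X)+N^{-p}.
\]

Suppose, for example, that the defects lie within a bounded distance of a bounded number of uniformly Lipschitz surfaces of diameter $O(N^{1/3})$. This allows grains, twins, and arbitrary surface reconstructions. Then $W=O(N^{1/3})$, so all such clusters are matched in time $\exp(N^{1/3+o(1)})$. If we know only that $M=O(N^{2/3})$, the time is $\exp(N^{4/9+o(1)})$ by Eq.~(\ref{width}).

\emph{Theorem 2.} There is an $n_0$ such that, for every fixed even $n\ge n_0$ and every $p$, the search comes within $N^{-p}$ of the GM energy in time $\exp(N^{4/9+o(1)})$.

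For $n=6$, Theorem 1 gives the same conclusion if the GMs have $O(N^{2/3})$ defects relative to some stable crystal. This is a quantitative form of the open crystallization conjecture \cite{BL}.

We now describe the search. Let $L$ be the power of two in $[8N,16N)$, and put
\[
\Omega=[0,L)^3,\qquad g=L^{-p-2},\qquad\tau=L^{-p-8}.
\]
Atoms are placed on the grid of spacing $g$. A \emph{box} $Q\subset\Omega$ is a half-open rectangular region with integer corners, and $|Q|$ is its volume. A \emph{fragment} in $Q$ is a set of at most $N$ grid points of $Q$.

The distance measure compares how two fragments act on their surroundings. The \emph{skin} of a fragment $Y$ consists of its atoms within distance 1 of the complement of $Q$. Its \emph{field} is $\phi_Y(z)=\sum V(z-x)$, summed over its remaining atoms $x$. If $Y$ and $Y'$ have the same number of atoms and the same skin, we set
\begin{equation}
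D(Y,Y')=\max_z|\phi_Y(z)-\phi_{Y'}(z)|,
\end{equation}
where $z$ runs over the grid points of $\Omega\setminus Q$ (an empty maximum is zero). Otherwise $D=\infty$.

The slots of a bank are indexed by \emph{templates}. A template is a bit string that specifies an atom number, a list of patches, and a list of multipoles $c\,\partial^\alpha V(z-z_0)$. A \emph{patch} consists of a box and some polynomial maps from cubes in $\mathbb Z^3$ to $\mathbb R^3$. It represents those values of the maps, rounded to the grid, that fall in its box. A constant map represents a single atom. The patches determine a skin, and their other atoms together with the multipoles determine a field. Thus $D$ extends to templates. Numbers are rational and written in binary, degrees are written in unary, and ill-formed strings are ignored.

The search runs in stages $w=1,2,\dots$. In stage $w$, each box has one slot for each template of at most $w$ bits. The boxes are processed in order of volume. For a unit box, the trial fragments are all those with at most 64 atoms. For a larger box, we take every cut into two boxes and splice every member of one bank with every member of the other, discarding results with more than $N$ atoms. Each slot keeps the trial fragment of lowest energy among those whose distance from its template is at most
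\begin{equation}
D_{\rm cut}(Q)=(4|Q|-3)\tau.
\end{equation}
The stage returns the best $N$-atom member of the bank of $\Omega$, and the best result so far is retained. There are polynomially many boxes and grid points, and all energies are rational. Stage $w$ therefore takes $2^{O(w)}N^{O(1)}$ steps.

A \emph{dissection} is a recursive cutting of $\Omega$ into unit boxes. The bank rule loses almost nothing along any dissection that has short templates.

\emph{Lemma 1.} Let $\tilde X$ consist of $N$ grid points, with at most 64 in each unit box. Suppose that, for every box $Q$ of some dissection, a template of at most $w$ bits is within distance $\tau$ of $\tilde X_Q=\tilde X\cap Q$. Then stage $w$ returns $Y$ with $E(Y)\le E(\tilde X)+N^{-p}/2$.

\emph{Proof.} We show by induction that the bank of each such $Q$ contains a $Y$ with
\begin{align*}
D(Y,\tilde X_Q)&\le(4|Q|-2)\tau,\\
E(Y)&\le E(\tilde X_Q)+4NL^3\tau(|Q|-1).
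\end{align*}
For a unit box, $\tilde X_Q$ itself competes for the slot of its template, and the claim follows.

Now let $Q$ be cut into $Q'$ and $Q''$, with fragments $Y'$ and $Y''$ given by induction. Skin atoms of $Q$ are skin atoms of $Q'$ or $Q''$. Hence $Y'\cup Y''$ has the same skin as $\tilde X_Q$, and is within $(4|Q|-4)\tau$ of it. Replace the two fragments by $\tilde X_{Q'}$ and $\tilde X_{Q''}$, one at a time. This changes their mutual interaction by at most $N(4|Q|-4)\tau$, so the splice obeys the energy bound.

The splice is within $D_{\rm cut}$ of the template of $\tilde X_Q$. The winner of that slot has no higher energy and is within $D_{\rm cut}+\tau$ of $\tilde X_Q$. This completes the induction. Finally, $4NL^6\tau\le N^{-p}/2$. $\square$

Short templates exist because an equilibrium is very smooth away from its defects. Estimates of this kind are known for the far field of a single defect \cite{EOS}. We need one that allows arbitrary defects and assumes no global reference lattice. Let $\Lambda$ be the full translation lattice of $\C$, with basis $h_1,h_2,h_3$. Write $\Delta_i$ for the forward difference along $h_i$, and $\Delta^\alpha$ for products of these.

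\emph{Lemma 2.} For a stable crystal there are $R,\eta,c>0$ and constants $C_m$ such that the following holds. Let an atom $x$ of an equilibrium be at distance $d\ge C_m$ from the defects. Then there is a map $y$ into $X$, defined on the sites within $cd$ of some $a\in\C$, with $y_a=x$ and $|y_b-y_{b'}|\ge|b-b'|/2$. Its image contains all atoms within $cd/2$ of $x$, and
\begin{equation}
|\Delta^\alpha y|\le C_m d^{1-|\alpha|},\qquad1\le|\alpha|\le m.\label{smooth}
\end{equation}

\emph{Proof.} We fix large constants $R_0,R,K$ and then small constants $\delta,\eta$, in this order. Take $R_0>|h_i|$ such that every point of space is within $R_0/4$ of a site. Call a pair of sites \emph{short} if its length is at most $R_0$. Every pair $b,b'$ is joined by a chain of $O(|b-b'|)$ short pairs along the segment between them. By the Cauchy--Schwarz inequality, pairs longer than $s$ therefore contribute $O(s^{-3})[u]^2$ to $[u]^2$.

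(i) We first label the atoms. For large $R$, an isometry that maps the sites in a ball of radius $R/8$ into $\C$ is a symmetry of $\C$. Indeed, there are finitely many candidates modulo $\Lambda$, and each one that is not a symmetry fails at a finite radius.

A match around a crystalline atom labels the nearby atoms by the sites in a ball of radius $R/2$. Only finitely many distances below $R$ occur in $\C$. So, for small $\eta$, two labellings that overlap in a ball of radius $R/8$ differ there by an isometry, and hence by a symmetry. If they agree on such a ball, the two matches are $O(\eta)$ apart, and the labellings agree wherever both are defined. A labelling thus continues uniquely over a step of length at most $R/8$, provided the atom reached is crystalline.

Suppose there is no defect within $4\rho$ of $x$, where $\rho\ge R$, and let $a$ be the label of $x$. Continue the labelling to each site $b$ with $|b-a|\le\rho$ in $\lceil16\rho/R\rceil$ steps. The steps go through the sites nearest to equally spaced points of the segment from $a$ to $b$. For endpoints within $R/8$ of each other, the two sequences of labellings agree at every step, by induction. We obtain a map $y$ that coincides with a labelling near every site. We call it a \emph{chart}. It is unique up to a symmetry of $\C$.

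For a crystalline atom $x=y_a$, define the curvature
\[
\kappa(x)=\max|y_{b+h}-y_{b'+h}-y_b+y_{b'}|,
\]
over sites $b,b'$ within $R_0$ of $a$ and vectors $h\in\Lambda$ with $|h|\le R_0$. It is independent of the labelling, and $\kappa\le4\eta$. Let $H(x,r)$ be the statement that every atom within $Kr$ of $x$ is crystalline and has $\kappa\le\delta/r$.

Assume $H(x,r)$ with $r\ge R$. A short pair within $4r$ of $a$ is moved next to $a$ by $O(r)$ basis translations. Summing the curvatures along the way, and then summing over chains, gives after a rigid motion of $X$
\begin{equation}
\begin{aligned}
|y_b-y_{b'}-(b-b')|&\le C\delta|b-b'|,\\
|\Delta_i(y_b-y_{b'})|&\le C\delta|b-b'|/r
\end{aligned}\label{lip}
\end{equation}
for all pairs in that ball. In particular $y$ is injective there.

The chart also covers every atom $x'$ within $r$ of $x$. To see this, choose $b$ to minimize $|y_b-x'|$. This distance is $O(R_0)$, since otherwise a step toward $x'$ would reduce it. Hence $x'$ is labelled.

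(ii) We next show that $H(x,r)$ and $r\ge C_m$ imply
\begin{equation}
|\Delta^\alpha(y_b-y_{b'})|\le C_mr^{-|\alpha|},\qquad|\alpha|\le m,\label{high}
\end{equation}
for short pairs within $r/4$ of $a$.

Let $s=c_mr$ with $c_m$ small. Split $V=V_1+V_2$ by a smooth cutoff, so that $V_1=V$ below $s/2$ and $V_1=0$ above $s$. The potential $\varphi(z)=\sum_{x'\in X}V_2(z-x')$ satisfies $|\nabla^j\varphi|\le C_js^{-3-j}$. Force balance reads
\begin{equation}
\sum_{0<|b'-b|\le2s}\nabla V_1(y_b-y_{b'})+\nabla\varphi(y_b)=0.\label{force}
\end{equation}

Put $\partial_i=r\Delta_i$ and $\omega=(y_b-y_{b'})/|b-b'|$. We regard $\omega$ as a function of the translation of the pair by $\Lambda$. All sums in norms are now weighted by $r^{-3}$. We prove by induction on $k\le m+2$ that
\begin{equation}
\|\partial^\beta\omega\|_2\le C,\qquad|\beta|\le k,\label{ind}
\end{equation}
uniformly over pairs of length at most $2s$. The domain is a ball whose radius starts at $3r/4$ and shrinks by $O(s)$ at each step. By Eq.~(\ref{lip}), $\omega$ and $\partial_i\omega$ are bounded pointwise, which gives the case $k=1$.

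Let $u=\partial^\alpha y$ with $|\alpha|=k+1$. Then $\|u\|_2\le Cr$ by Eq.~(\ref{ind}). Apply $\partial^\alpha$ to Eq.~(\ref{force}), using the mean value formula for the first difference and the product rule for the rest. This gives
\begin{equation}
\sum_{b'}\big(A_{bb'}(u_b-u_{b'})+|b-b'|^{-7}F_{bb'}\big)+r^{-4}f_b=0.\label{lin}
\end{equation}
Here $A_{bb'}=A_{b'b}$ is an average of $\nabla^2V_1$ over vectors within $C\delta|b-b'|$ of $b-b'$, and $F_{bb'}=-F_{b'b}$. Both $F$ and $f$ are sums of bounded coefficients times products of shifted differences $\partial^\beta\omega$. Each factor has order at most $k$, and the total order is at most $k+1$.

These products are bounded in $L^2$. By the discrete Sobolev inequalities, factors of order at most $\max(1,k-2)$ are bounded pointwise, and those of order $k-1$ are bounded in $L^4$. A factor of order $k$ is accompanied only by one of order 1. Otherwise at most two factors are unbounded, and they have order $k-1$.

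For small $\delta$ and large $s$, the coefficients $A$ satisfy Eq.~(\ref{stab}) with $\gamma/2$. This is because pairs shorter than $s/4$ are perturbed by $O(\delta)|b-b'|^{-8}$, and longer pairs contribute $O(s^{-3})[u]^2$.

Take a cutoff $\zeta$ with $|\nabla\zeta|\le C/r$, put $v=\zeta u$, and test Eq.~(\ref{lin}) against $\zeta^2u$. We use the identity
\begin{align*}
&(u_b-u_{b'})\cdot A(\zeta_b^2u_b-\zeta_{b'}^2u_{b'})\\
&\quad=(v_b-v_{b'})\cdot A(v_b-v_{b'})-(\zeta_b-\zeta_{b'})^2u_b\cdot Au_{b'}
\end{align*}
and the convergence of $\sum_{b'}|b-b'|^{-6}$. The result is
\[
[v]^2\le C\big([v]+r^{-1}\|u\|_2+r^{-2}\|u\|_2^2\big),
\]
so $[v]\le C$. This is Eq.~(\ref{ind}) at order $k+1$ for short pairs, and longer pairs follow by summing over chains. The Sobolev inequality then gives Eq.~(\ref{high}).

(iii) We now show that $H(x,r)$ with $r\ge r_0=\delta/(4\eta)$ implies $\kappa(x)\le\delta/(2r)$.

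Let $G(h)$ list the vectors $y_{b+h}-y_{b'+h}$ for $b,b'$ within $R_0$ of $a$, and let $G_0$ list the vectors $b-b'$. Each $G(h)$ is within $O(\eta)$ of an orthogonal image of $G_0$. We orient $X$ so that $G(0)=G_0+O(\eta)$. For $j=\lfloor\sqrt\eta\,r\rfloor\ge1$, Eq.~(\ref{high}) gives
\[
G(jh_i)=G(0)+j\Delta_iG(0)+O(\eta)=G_0+O(\sqrt\eta).
\]
An orthogonal matrix within $O(\sqrt\eta)$ of the identity differs from it by a skew matrix plus $O(\eta)$. Therefore
\[
\Delta_iG(0)=S_iG_0+O(\sqrt\eta/r)
\]
with $S_i$ skew.

The array $h_l\cdot S_ih_k$ is antisymmetric in $k,l$. Since $\Delta_i\Delta_ky=\Delta_k\Delta_iy$, it is also symmetric in $i,k$ up to $O(\sqrt\eta/r)$. Applying the two transpositions alternately, three times each, returns the array with the opposite sign. Hence $S_i=O(\sqrt\eta/r)$. Using Eq.~(\ref{high}) once more for the other vectors $h$, we get $\kappa(x)\le C\sqrt\eta/r+C/r^2$. The constant is independent of $\eta$, so this is at most $\delta/(2r)$ for small $\eta$.

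(iv) Finally, for $r=2^jr_0$, the statement $H(x,r)$ holds whenever $x$ is farther than $2Kr$ from the defects. For $j=0$ this follows from $\kappa\le4\eta$. If $x$ is farther than $4Kr$, every atom $x'$ within $2Kr$ of it satisfies $H(x',r)$ by induction. Step (iii) then gives $H(x,2r)$. Taking the largest admissible $r$ in Eqs.~(\ref{lip}) and (\ref{high}) proves the lemma. $\square$

\emph{Proof of Theorem 1.} An equilibrium has no gap wider than 1 in any coordinate, since the two sides would attract each other. We can therefore translate $X$ to lie at distance at least $L/4$ from $\partial\Omega$. We can also keep all its coordinates at least $1/(4N)$ from the integers, because each atom excludes only a fraction $1/(2N)$ of the shifts along an axis. Let $\lambda$ be a power of two in $(N^{\theta/4}/2,N^{\theta/4}]$, and let $m$ be a large constant depending on $p$ and $\theta$.

Subdivide $\Omega$ dyadically. Stop at a cube of side $\ell$ when its distance from the defects is at least $\lambda\ell$, or when $\ell=1$. Call the resulting cubes \emph{cells}.

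If a cell of the first kind contains an atom, apply Lemma 2 there. On each translate of $\Lambda$ in $\C$, use Newton's interpolation polynomial of degree $m-1$ on an index cube of side $O(\ell)$. By Eq.~(\ref{smooth}) its error is at most $C_m\ell\lambda^{1-m}\le g/4$. Its coefficients can be rounded to $O(\log N)$ bits with a further error of $g/4$. Any other nonempty cell contains at most 64 atoms, which we list.

Every cell thus has a patch of $O(\log N)$ bits. Each point generated by its maps is within $2g$ of an atom, and lies in the same unit box as that atom. The patch therefore represents exactly the atoms of the cell. Together the patches define a configuration $\tilde X$ with at most 64 atoms in each unit box, and
\[
|E(\tilde X)-E(X)|\le CNg\le N^{-p}/2.
\]

To construct a template for a box $Q$, subdivide $\Omega$ again. Stop at a cube of side $\ell$ as soon as it is disjoint from $Q$, lies at distance at least $\lambda\ell$ from the complement of $Q$, or is a cell. Cubes of the first kind are ignored. Those of the third kind are represented by their patches, restricted to $Q$.

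A cube of the second kind contains no skin atom. We replace its atoms by their multipole expansion of degree $m-1$ about its center. By Taylor's theorem, the total error outside $Q$ is at most $C_mN\lambda^{-m}\le\tau/2$. Rounding the moments to $O(\log N)$ bits gives a template within $\tau$ of $\tilde X_Q$.

It remains to count the cubes. Define the \emph{cost} of a rectangle as the number of dyadic cubes, of all sides $s$ with $1\le s\le\lambda L$, that contain a defect within $3s$ of the rectangle. If a cube of side $\ell$ is subdivided, there is a defect within $\lambda\ell$ of it and within $3\lambda\ell$ of $\partial Q$. A dyadic cube of side $s=\lambda\ell$ accounts in this way for $O(\lambda^3)$ subdivided cubes. The template therefore has $O(\lambda^3\log N)$ bits per unit of cost of the six faces of $Q$, apart from a bounded number of entries.

The faces of $\Omega$ have cost $O(\log N)$, because only $s\ge L/12$ contributes. Consider a box with longest side $t\ge2$, and cut that side at a uniformly random interior integer position. For $s\le t$, the defects within $3s$ of the box occupy $O(Wt/s)$ dyadic cubes of side $s$. Each is counted with probability $O(s/t)$. For $s>t$, only $O(1)$ cubes can be counted. Hence some cut has cost $O(W\log N)$.

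Choose such cuts recursively. Every face in the resulting dissection is contained in a cut or in a face of $\Omega$. All the required templates therefore have $O(W\lambda^3\log^2N)$ bits. Lemma 1 and the running time of the stages complete the proof. $\square$

For Theorem 2 we must count the defects of a GM. We adapt the method of Theil and of Flatley and Theil \cite{theil}, who transfer long-range forces to nearest-neighbor bonds. Their three-dimensional result uses a three-body term. We use instead the theorem of Hales \cite{hales}: a nonempty packing of equal balls in which each ball touches twelve others is a stacking of hexagonal layers.

\emph{Proof of Theorem 2.} We show that a relaxed hexagonal close packing (hcp) is stable and that a GM has $O(N^{2/3})$ defects relative to it. Until the last paragraph of the proof, constants are independent of $n$, and $o(1)$ refers to $n\to\infty$. Put
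\[
\epsilon_2=2^{-n/2},\qquad\epsilon_3=(8/3)^{-n/2}.
\]
Any fixed power of $n$ times $\epsilon_2^2$ or $1.7^{-n}$ is $o(\epsilon_3)$.

(i) Consider hcp with bond lengths $\rho_1$ within layers and $\rho_2$ between layers. Minimize its energy per atom over $|\rho_i-1|\le1/n$, and call the resulting crystal $\C$ and its energy per atom $E_\infty$. In this range $V(\rho_i)+1\ge cn^2(\rho_i-1)^2$, while the energy of the longer pairs has gradient $O(n\epsilon_2)$. The minimum is therefore interior, with $\rho_i-1=O(\epsilon_2/n)$ and $V'(\rho_i)=O(n\epsilon_2)$. Comparison with $\rho_1=\rho_2=1$ gives
\begin{equation}
E_\infty\le-6+3V(\sqrt2)+V(\sqrt{8/3}).\label{bulk}
\end{equation}

The crystal is tiled face to face by tetrahedra and octahedra. These are infinitesimally rigid, and near the regular shape they are smooth functions of their edge lengths. Cut each octahedron into four tetrahedra and interpolate a displacement $u$ affinely. Korn's inequality then bounds $[u]^2$ by a constant times the sum of the squared linearized bond elongations. That sum enters Eq.~(\ref{stab}) with coefficients $V''(\rho_i)\ge1$, and all other terms are $o(1)[u]^2$. Thus $\C$ is stable.

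(ii) Let $X$ be a GM, and let $E_x=\frac12\sum_{x'\ne x}V(x-x')$. We have $E_x\le0$, since otherwise $x$ could be moved far away. For an atom of a closest pair, a packing bound gives $r_{\min}^{-2n}\le Cr_{\min}^{-n}$. Hence $r_{\min}\ge1-C/n$.

Fix a large matching radius and a small tolerance $\eta_0$. Call two atoms \emph{bonded} if their distance is at most $1+\nu$, where $\nu$ is a small constant. Call an atom \emph{flawed} if it has fewer than twelve bonds, or fewer than two atoms at distances in $[1.6,1.66]$. Let $Z$ be the number of flawed atoms.

In a stacking, each site has twelve others at distance 1, six at $\sqrt2$, and $j\le2$ at $\sqrt{8/3}$. All the rest are at distance at least $\sqrt3$. Only hcp has $j=2$ at every site. By compactness, the kissing number twelve, and the theorem of Hales, we can choose $\nu$ and $R_1$ so that the following statements hold for large $n$. No atom has more than twelve bonds. If all atoms within $R_1$ of $x$ have twelve, then a stacking matches $X$ around $x$. If none of them is flawed, then hcp matches $X$ around $x$.

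In the last case each bond $e$ at $x$ has a type $i$, within or between layers. We write $\xi_e=r_e-\rho_i$ for its elongation. Fix $K\gg R_1$. Let $\mathcal B$ be the set of the $O(Z)$ atoms within $4K$ of a flawed atom, and let $\mathcal G$ be the rest. Put $\sigma_x=\sum_{e\ni x}(r_e-1)^2$ and
\[
S=\sum_{x\in\mathcal B}\sigma_x+\sum_{x\in\mathcal G}\sum_{e\ni x}\xi_e^2.
\]
Since $(\rho_i-1)^2=o(\epsilon_3)$, the sum of $\xi_e^2$ over all bonds that have a type is at most $CS+o(\epsilon_3)Z$. The same bound holds for the sum of $(r_e-1)^2$ over the bonds within a bounded distance of $\mathcal B$.

(iii) We first treat $\mathcal B$. Every bond has $V(r)+1\ge(r-1)^2/4$. An atom with $k$ bonds therefore satisfies
\[
E_x-E_\infty\ge(12-k)/2+\sigma_x/8-o(1).
\]
We use this bound within $R_1$ of an atom with fewer than twelve bonds. The gain of at least $1/2$ at that atom pays for the errors and for the flaws near it.

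Around any other atom a stacking matches $X$. The pairs near $\sqrt2$ are diagonals of octahedra. Those near $\sqrt{8/3}$ join the tips of two tetrahedra that share a face. These distances differ from their ideal values by $O(\sqrt{\bar\sigma})$, where $\bar\sigma$ is the sum of $\sigma_{x'}$ over atoms within distance 3 of $x$. By Taylor's theorem, their energies change by at most
\[
Cn\epsilon_2\sqrt{\bar\sigma}+o(1)\bar\sigma\le o(\epsilon_3)+o(1)\bar\sigma.
\]
Longer pairs contribute $o(\epsilon_3)$. With Eq.~(\ref{bulk}) we obtain
\[
E_x-E_\infty\ge(2-j)\epsilon_3+\sigma_x/8-o(\epsilon_3)-o(1)\bar\sigma.
\]
Such an atom is flawed only if $j<2$. Summing both cases gives
\begin{equation}
\sum_{\mathcal B}(E_x-E_\infty)\ge\frac{\epsilon_3Z}{2}+\frac18\sum_{\mathcal B}\sigma_x-o(1)S.\label{bad}
\end{equation}

(iv) In $\mathcal G$ we cannot afford a fixed error per atom, so we expand about $\C$. Each bond satisfies
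\begin{equation}
V(r_e)\ge V(\rho_i)+V'(\rho_i)\xi_e+c\xi_e^2.\label{tan}
\end{equation}
This holds by convexity when $|r_e-1|\le c'/n$. Otherwise it holds because $V(r_e)-V(\rho_i)$ exceeds a positive constant.

All other pairs at an atom of $\mathcal G$ are longer than 1.4. On this range write $V=\sum_\ell U_\ell$, with $\ell=4,8,16,\dots$, using a smooth partition of unity in which $U_\ell$ is supported in $[\ell/4,\ell]$. Let $\mu_\ell$ be the $C^2$ norm of $U_\ell$ on this range. Then $\mu_4=o(1)$, and for every fixed $C$
\begin{equation}
\sum_{\ell\ge8}\ell^C\mu_\ell=O(n^22^{-n})=o(\epsilon_3).\label{tail}
\end{equation}

An \emph{$\ell$-fault} is a flawed atom or a bond with $|\xi_e|>c_0\ell^{-3}$, where $c_0$ is small. There are at most $Z+C\ell^6\sum\xi_e^2$ of them. We take $\eta_0$ so small that the only 4-faults are the flawed atoms. Call $x$ \emph{$\ell$-regular} if there is no $\ell$-fault within $K\ell$ of it. Thus $\mathcal G$ is the set of 4-regular atoms.

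An $\ell$-regular atom has a chart of radius $4\ell$, by the continuation argument in step (i) of Lemma 2. Each site is reached from the center by a chain of $O(\ell)$ polyhedra that share faces. Its position is obtained by composing $O(\ell)$ rigid motions. It is therefore a smooth function of $O(\ell)$ bond lengths, with first and second partial derivatives $O(\ell)$. It follows that the chart is within $O(c_0/\ell)$ of an isometric copy of $\C$, so it labels every atom within $3\ell$ of $x$ exactly once.

Let $E_{x,\ell}$ and $E_{\infty,\ell}$ be the contributions of $U_\ell$ to $E_x$ and $E_\infty$. Taylor's theorem gives
\begin{equation}
E_{x,\ell}-E_{\infty,\ell}=\sum_ec_\ell(x,e)\xi_e+O\Big(\ell^C\mu_\ell\sum_e\xi_e^2\Big),\label{exp}
\end{equation}
where $e$ runs over the bonds of the chart. The coefficients are $O(\ell^C\mu_\ell)$. For $\ell=4$ they are $O(n\epsilon_2)$, since they involve $U_4'$ only at the distances of $\C$. By averaging the choice of chains, we make them invariant under the symmetries of $\C$, and hence independent of the chart.

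The bonds of each type form a single orbit of these symmetries. In $\C$, the sum of $c_\ell(x,e)$ over $x$ is therefore a number $T_{\ell,i}$ that depends only on the type of $e$. There are three bonds of each type per atom. Applying Eq.~(\ref{exp}) to a uniform change of $\rho_i$, and using the minimality of $E_\infty$, we find
\begin{equation}
V'(\rho_i)+\sum_\ell T_{\ell,i}=0.\label{cancel}
\end{equation}

Now sum Eq.~(\ref{tan}) over the bonds at atoms of $\mathcal G$, with weight $1/2$ for each such endpoint. Add Eq.~(\ref{exp}), summed over all $\ell$ and all $\ell$-regular atoms. By Eq.~(\ref{cancel}), the linear terms cancel except for the terms of scale $\ell$ that are missing within $O(\ell)$ of an $\ell$-fault. There are three sources of error.

First, for $\ell\ge8$, we have the missing linear terms and the energies $E_{x,\ell}-E_{\infty,\ell}$ of atoms that are not $\ell$-regular. Together they are $O(\ell^C\mu_\ell)$ per $\ell$-fault. By Eq.~(\ref{tail}) their total is $o(\epsilon_3)Z+o(1)S$.

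Second, the missing terms from Eq.~(\ref{tan}) and from $\ell=4$ involve $O(Z)$ bonds. Each costs at most $Cn\epsilon_2|\xi_e|\le\xi_e^2/n+o(\epsilon_3)$.

Third, the quadratic remainders in Eq.~(\ref{exp}) total $o(1)\sum\xi_e^2$.

All three errors are $o(\epsilon_3)Z+o(1)S$. Adding Eq.~(\ref{bad}), we conclude that for large $n$
\begin{equation}
E(X)-NE_\infty\ge\epsilon_3Z/4+cS.
\end{equation}

(v) Fix such an $n$. The $N$ sites of $\C$ nearest to a point have energy $NE_\infty+O(N^{2/3})$. Hence $Z+S=O(N^{2/3})$. For the $R$ and $\eta$ of Theorem 1, the chain construction shows that every defect is within a bounded distance of a flawed atom, or of a bond whose $|\xi_e|$ exceeds a fixed positive threshold. Thus $M=O(N^{2/3})$, and Theorem 1 with Eq.~(\ref{width}) gives the result. $\square$

These results are asymptotic. The constants are large, $n_0$ has not been evaluated, and no computations were performed, so we report no new energies for the sizes studied in Ref.~\cite{LLL}. For $n=6$ we have neither checked Eq.~(\ref{stab}) for a particular crystal nor proved crystallization. Without these inputs one can declare every atom a defect, and the same proof reaches the GM energy in time $\exp(N^{2/3+o(1)})$. Any bound $M\le N^{1-c}$ for the GMs, relative to a stable crystal, would lower this exponent with no change to the search.

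Theorem 1 uses only the smoothness of $V$, the decay of its derivatives, and the separation and polynomial diameter of the cluster. We therefore expect it to extend to other pair potentials and to mixtures, where the crystal is often not known in advance.

\end{document}
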